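\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\En}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\Dt}{|D_t|^{1/2}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\begin{document}

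\title[The parabolic Kato problem on rough domains]{The Kato square root problem for parabolic and higher-order systems on rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Kato square root problem for parabolic systems on cylinders: the domain of $\sqrt{\partial_t+L(t)}$ is the energy space. The operators $L(t)$ are in divergence form and of any even order, with coefficients that are merely bounded and measurable in space and time. The boundary conditions only need to be local and to admit a Sobolev extension operator. In particular, under Dirichlet conditions the base of the cylinder may be any open set. The square root problem for elliptic systems of higher order is solved in the same generality. The proof rests on a local non-homogeneous $Tb$ theorem in which a matrix-valued capacity takes the place of the measure.
\end{abstract}

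\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and motivation}
The square root problem of Kato \cite{Kato} and Lions \cite{Lions} asks whether the square root of an accretive differential operator has the energy space as its domain. This does not follow from abstract Hilbert space theory \cite{McI72}. For elliptic operators on $\R^n$ with bounded measurable coefficients it was proved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}, and for systems of higher order on $\R^n$ in \cite{AHMT}. Two later developments are relevant here.

The first concerns boundary conditions for elliptic operators of second order. Following \cite{AT,AKM,EHT}, Bechtel, Egert and Haller-Dintelmann \cite{BEH} treated mixed problems whose Dirichlet part is Ahlfors--David regular, on sets that are locally uniform near the Neumann part. See also \cite{BHSTW}, and \cite{BR} for Robin conditions. A result for second-order elliptic operators on arbitrary domains was announced in the preprint \cite{BO}. The later paper \cite{BEH} describes the problem on general open sets as open, and we make no use of that announcement.

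The second concerns parabolic operators. On the whole space and for second order, the square root problem was solved by Nystr\"om \cite{Nys} for time-independent coefficients, and by Auscher, Egert and Nystr\"om \cite{AEN} for measurable ones; a shorter proof is in \cite{AtEN}. On cylinders, Ouhabaz \cite{Ouh} obtained the result for coefficients with some regularity in time. The problem on cylinders without such regularity is raised by Bechtel, Hutcheson, Schmatzler, Tasci and Wittig \cite[Section 1]{BHSTW}.

This paper solves that problem. The solution covers systems of every order and needs no assumption on the Dirichlet part of the boundary.

\subsection*{Boundary conditions}
Fix integers $n,m,N\ge1$ and a non-empty open set $O\subset\R^n$. Functions take values in $\C^N$ unless they are used as multipliers. We write
\[
Jv=(\partial_x^\alpha v)_{|\alpha|\le m}
\]
for the array of spatial derivatives, and $\J$ for the finite-dimensional Hilbert space in which it takes its values. The norm of $W^{m,2}(O)$ is $\|Jv\|_2$.

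A closed subspace $V$ with $W^{m,2}_0(O)\subset V\subset W^{m,2}(O)$ is called {\em admissible} if
\begin{equation}\label{local}
\chi v\in V\qquad\text{for all }v\in V\text{ and }\chi\in C_c^\infty(\R^n;\C),
\end{equation}
and there is a linear map $\Ext:V\to W^{m,2}(\R^n)$ such that
\begin{equation}\label{ext}
(\Ext v)|_O=v,\qquad \|\Ext v\|_2\le\kappa\|v\|_2,\qquad \|J\Ext v\|_2\le\kappa\|Jv\|_2.
\end{equation}
The main examples are the following.
\begin{itemize}
\item[a)] $V=W^{m,2}_0(O)$ is admissible for {\em every} open set $O$, with $\Ext$ the extension by zero.
\item[b)] On a bounded Lipschitz domain, Stein's operator \cite[Chapter VI]{Stein} satisfies \eqref{ext}, so only \eqref{local} is needed. This covers Neumann conditions, mixed conditions with any closed Dirichlet part, and the space $W^{2,2}\cap W^{1,2}_0$ of the hinged plate.
\item[c)] Let $D\subset\partial O$ be any closed set such that $O$ is locally uniform near $\partial O\setminus D$ in the sense of \cite{BEH}. Then the closure of $C_c^\infty(\R^n\setminus D)|_O$ is admissible, by the extension theorem of \cite{BBHT} and \cite[Proposition 2.5]{BEH}. Different components of $v$ may have different sets $D$.
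\end{itemize}

\subsection*{Parabolic operators}
Let $A$ be a bounded measurable function on $O\times\R$ whose values are linear maps of $\J$. We assume the G\aa rding inequality: for some $\lambda>0$ and almost every $t$,
\begin{equation}\label{garding}
\re\int_O A(x,t)Jv\cdot\overline{Jv}\,dx\ge\lambda\|Jv\|_2^2,\qquad v\in V.
\end{equation}
Equations are tested against the functions $\phi(x,t)=\eta(t)v(x)$, where $\eta\in C_c^1(\R)$ and $v\in V$ has bounded support. If $Ju$ and $F$ are square integrable on bounded subsets of $O\times\R$, we define the functionals $Hu=\partial_tu+J^*AJu$ and $J^*F$ by
\[
\langle Hu,\phi\rangle=\iint_{O\times\R}\big(-u\cdot\overline{\partial_t\phi}+AJu\cdot\overline{J\phi}\big),\qquad
\langle J^*F,\phi\rangle=\iint_{O\times\R}F\cdot\overline{J\phi}.
\]
On the domain $\{u\in L^2(\R;V):Hu\in L^2(O\times\R)\}$, the operator $H$ is maximal accretive in $L^2(O\times\R)$, so it has a square root. Its {\em energy space} is
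\[
\En=L^2(\R;V)\cap W^{1/2,2}(\R;L^2(O)),\qquad \|u\|_\En^2=\|Ju\|_2^2+\|\Dt u\|_2^2.
\]

\begin{thm}\label{main}
Let $V$ be admissible and let $A$ satisfy \eqref{garding}. Then $\dom\sqrt H=\En$, and
\[
C^{-1}\|u\|_\En\le\|\sqrt Hu\|_2\le C\|u\|_\En,\qquad u\in\En,
\]
where $C$ depends only on $n,m,N,\kappa,\lambda$ and $\|A\|_\infty$.
\end{thm}

The theorem has two limitations. The space $V$ does not vary with time, and nothing is claimed about Neumann conditions on sets without an extension operator.

\subsection*{Elliptic operators}
If $A$ does not depend on $t$, let $L=J^*AJ$ be the operator in $L^2(O)$ associated with the form $\int_OAJv\cdot\overline{Jw}$ on $V$.

\begin{thm}\label{elliptic}
Under these assumptions, $\dom\sqrt L=V$ and $\|\sqrt Lv\|_2\eqsim\|Jv\|_2$, with constants as in Theorem \ref{main}.
\end{thm}

For $m\ge2$ and measurable coefficients we know of no earlier result of this kind even on Lipschitz domains. Neither truncations nor bi-Lipschitz changes of variables preserve $W^{m,2}$ in this case. Under Dirichlet conditions, the estimates are also scale invariant.

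\begin{cor}\label{homog}
Let $O$ be any open set and $V=W_0^{m,2}(O)$. Suppose that the form involves only derivatives of order $m$, and that \eqref{garding} holds with $\|\nabla^mv\|_2$ in place of $\|Jv\|_2$. Then $\dom\sqrt H=\En$ and
\[
\|\sqrt Hu\|_2\eqsim\|\nabla^mu\|_2+\|\Dt u\|_2.
\]
If $A$ does not depend on $t$, then $\dom\sqrt L=V$ and $\|\sqrt Lv\|_2\eqsim\|\nabla^mv\|_2$. The constants are independent of $O$.
\end{cor}

\subsection*{Testing functions}
Our method comes from local $Tb$ theorems, which go back to Christ \cite{Christ}. In the non-homogeneous theorem of Nazarov, Treil and Volberg \cite{NTV}, and in its development by Hyt\"onen and V\"ah\"akangas \cite{HV}, each cube carries a testing function that is non-degenerate only in its mean over that cube. These unrelated functions are first organized into a coherent family. The resulting adapted conditional expectations are then compared with the ordinary ones by Carleson embeddings. The measure need not be doubling.

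We follow this plan with a capacity in place of the measure. The capacity of a polynomial on a cube is the least energy needed to correct the polynomial so that it obeys the boundary conditions; compare \cite[Chapter 14]{Mazya}. It is a quadratic form, it need not be doubling, and its eigenvalues may have very different sizes. We therefore obtain the coherent family by minimization instead of a stopping time. The Carleson embedding that we use is the matrix-weighted one of Culiuc and Treil \cite{CT}.

Several other ideas are borrowed. The use of resolvents as testing functions and the approximation by a principal part follow \cite{AHLMT}, and \cite{AEN,AtEN} in the parabolic case. Proposition \ref{dorronsoro} is a weighted form of Dorronsoro's inequality \cite{Dor}. Modelling a scalar capacity on a tree is classical \cite{BP}. The square root theorems on the whole space are not used.

\subsection*{Organization of the paper}
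Section \ref{prep} recalls two standard theorems and builds a smooth substitute for dyadic cubes. Section \ref{sec:Tb} contains the local $Tb$ theorem. Section \ref{sec:norm} treats polynomial approximation, which is used in Section \ref{sec:dec} to reduce the resolvent of $H$ to a principal part of finite rank. Sections \ref{sec:cap} and \ref{sec:test} verify the hypotheses of the $Tb$ theorem for this principal part. Theorem \ref{main} is proved in Section \ref{sec:synth}, and the other two results in Section \ref{sec:ell}.

\section{Preparations}\label{prep}

\subsection*{Notation}
Implicit constants depend only on the parameters listed in Theorem \ref{main}. The norm $\|\cdot\|_2$ is taken over the set on which the function is defined. The tensor of all spatial derivatives of order $j$ is $\nabla^ju$. The Fourier transform is unitary, and $(\xi,\sigma)$ is dual to $(x,t)$. Let $\Pol$ be the space of $\C^N$-valued polynomials in $x$ of degree at most $m$. Elements of $\Pol$ and $\J$ are regarded as functions on $\R^{n+1}$.

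The interpolation inequality
\begin{equation}\label{interp}
s^{j-m}\|\nabla^jv\|_2\lesssim s^{-m}\|v\|_2+\|\nabla^mv\|_2,\qquad 0\le j\le m,\quad s>0,
\end{equation}
holds on $\R^n$ and on cubes of side $s$. Applied to $\Ext v$, it gives
\begin{equation}\label{interpV}
s^{j-m}\|\nabla^jv\|_2\lesssim\|v\|_{V_s}:=\big(s^{-2m}\|v\|_2^2+\|Jv\|_2^2\big)^{1/2},\qquad v\in V.
\end{equation}

\subsection*{Parabolic equations on the line}
We use Lions' existence theorem \cite[Chapter 3, Section 1]{LM} in the following form. The space $V$ may carry any equivalent Hilbert norm, and $V\subset L^2(O)\subset V^*$.

\begin{thm}\label{lions}
Let $\mathfrak b_t$, $t\in\R$, be a measurable family of sesquilinear forms on $V$ with $|\mathfrak b_t(v,w)|\le M\|v\|_V\|w\|_V$ and $\re\mathfrak b_t(v,v)\ge c\|v\|_V^2$, where $c>0$. For $\Phi\in L^2(\R;V^*)$, the equation $\partial_tv+\mathfrak b_t(v,\cdot)=\Phi$ has exactly one solution in $L^2(\R;V)$, and
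\[
\|v\|_{L^2(\R;V)}+\|\partial_tv\|_{L^2(\R;V^*)}\le C(c,M)\|\Phi\|_{L^2(\R;V^*)}.
\]
\end{thm}

The same bound holds for $\|\Dt v\|_2$, since by Plancherel's theorem its square is at most the product of the two norms on the left. It follows in the usual way that $H$ is invertible and maximal accretive, that $\dom H\subset\En$, and that $H^*=-\partial_t+J^*A^*J$.

\subsection*{Quadratic estimates}
By McIntosh's theorem \cite{McI86}, \cite[Chapter 7]{Haase}, an injective maximal accretive operator $Z$ on a Hilbert space satisfies
\begin{equation}\label{mcintosh}
\|\sqrt Zu\|^2\eqsim I(u):=\int_0^\infty\|u-(1+\tau Z)^{-1}u\|^2\,\frac{d\tau}{\tau^2},\qquad u\in\dom Z,
\end{equation}
with absolute constants.

\begin{lem}\label{discrete}
Let $\tau_0>0$ and $\tau_k=4^{-mk}\tau_0$. If the right hand side below is finite, then $u\in\dom\sqrt Z$ and
\[
\|\sqrt Zu\|^2\lesssim\tau_0^{-1}\|u\|^2+\sum_{k\ge0}\tau_k^{-1}\|u-(1+\tau_kZ)^{-1}u\|^2.
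\]
\end{lem}

\begin{proof}
For $\tau\le\tau'$ we have
\[
1-(1+\tau Z)^{-1}=\big[1-(1-\tau/\tau')(1+\tau Z)^{-1}\big]\big[1-(1+\tau'Z)^{-1}\big],
\]
and each factor has norm at most $2$. Hence the right hand side of the lemma dominates $I(u)$. The vectors $u_\delta=(1+\delta Z)^{-1}u\in\dom Z$ satisfy $I(u_\delta)\le I(u)$ and tend to $u$ as $\delta\to0$. Apply \eqref{mcintosh} to them, and use that the graph of $\sqrt Z$ is weakly closed.
\end{proof}

\subsection*{Smooth cubes}
We need weights that split exactly into smaller copies of themselves, as indicators of dyadic cubes do, but that vary slowly on their own scale.

\begin{lem}\label{phi}
There are $\varphi\in C^{m+1}(\R)$ and numbers $p_j>0$ such that
\[
\varphi(x)\eqsim e^{-2|x|},\qquad |\varphi^{(i)}|\lesssim\varphi\quad(i\le m+1),
\]
\[
\sum_{j\in\Z}\varphi(x-j)=1,\qquad \varphi(x)=\sum_{j\in\Z}p_j\varphi(2x-j).
\]
\end{lem}

\begin{proof}
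Let $\zeta_k$ and $\nu_k$, $k\ge1$, be independent random variables, where $\mathbf P(\zeta_k=j)=ce^{-|j|}$ for $j\in\Z$, and $\nu_k$ is binomial with parameters $m+3$ and $1/2$. Let $\varphi$ be the density of $Y=\sum_k2^{-k}(\zeta_k+\nu_k)$.

The variable $\sum_k2^{-k}\nu_k$ is distributed as a sum of $m+3$ independent uniform variables on $[0,1]$. Its density $B$ belongs to $C_c^{m+1}(\R)$ and satisfies $\sum_jB(x-j)=1$. This identity passes to $\varphi$. It also shows that
\[
\varphi_0(x)=c\sum_je^{-|j|}B(x-j/2)
\]
is comparable to $e^{-2|x|}$, and its derivatives up to order $m+1$ are $O(e^{-2|x|})$. Now $\varphi(x)=\mathbf E\varphi_0(x-Y')$ with $Y'=\sum_{k\ge2}2^{-k}\zeta_k$. Jensen's inequality gives $\mathbf Ee^{2|Y'|}\le(\mathbf Ee^{|\zeta_1|/2})^2<\infty$, so $\varphi$ inherits the bounds of $\varphi_0$. Finally, $2Y-\zeta_1-\nu_1$ is a copy of $Y$ independent of $\zeta_1+\nu_1$. This gives the last identity with $p_j=2\mathbf P(\zeta_1+\nu_1=j)$.
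\end{proof}

Put $\psi(x,t)=\varphi(x_1)\cdots\varphi(x_n)\varphi(t)$ and $\Delta(x,t)=(2x,4^mt)$. Using the last identity of Lemma \ref{phi} once in each $x_i$ and $2m$ times in $t$, we get
\[
\psi(z)=\sum_{j\in\Z^{n+1}}c_j\psi(\Delta z-j),\qquad c_j>0.
\]
A {\em cube} of generation $k\ge0$ will from now on be a sequence $Q=(j_0,\dots,j_k)$ in $\Z^{n+1}$. Its side length is $\ell(Q)=2^{-k}$, and the set $\ch(Q)$ of its children consists of the sequences $(Q,j)$. We write $Q^{(1)}$ for the parent, $Q<S$ if $Q$ is a proper descendant of $S$, and $\D_k$ for the set of cubes of generation $k$.

Define $\psi_{(j_0)}(z)=\psi(z-j_0)$. If $\psi_Q(z)=a\psi(\Delta^kz-i)$ has been defined, put $\psi_{(Q,j)}(z)=ac_j\psi(\Delta^{k+1}z-\Delta i-j)$. Then
\begin{equation}\label{split}
\psi_S=\sum_{Q\in\ch(S)}\psi_Q,\qquad \sum_{Q\in\D_k}\psi_Q=1.
\end{equation}
Each $\psi_Q$ is a product of functions of one variable. Let $\omega_Q=\psi_Q^{1/2}$. If $\theta$ is one of $\psi_Q$, $\omega_Q$ and $\omega_Q^{-1}$, then
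\begin{equation}\label{slow}
|\nabla^j\theta|\lesssim\ell(Q)^{-j}\theta\quad(j\le m+1),\qquad|\partial_t\theta|\lesssim\ell(Q)^{-2m}\theta.
\end{equation}

\subsection*{Weighted spaces}
We write
\[
\|f\|_Q=\|\omega_Qf\|_2,\qquad\mu(Q)=\int_{\R^{n+1}}\psi_Q,\qquad\langle f\rangle_Q=\frac1{\mu(Q)}\int_{\R^{n+1}}f\psi_Q.
\]
By \eqref{split}, the sum of $\|f\|_Q^2$ over the cubes $Q\le S$ of any one generation equals $\|f\|_S^2$.

Let $W(Q)$ be the space of functions $u$ on $\R^{n+1}$ with $\|Ju\|_Q<\infty$, normed by
\[
\|u\|_{Q,m}^2=\sum_{j=0}^m\ell(Q)^{2(j-m)}\|\nabla^ju\|_Q^2.
\]
Since $\ell(Q)\le1$, we have $\|Ju\|_Q\le\|u\|_{Q,m}$. Moreover,
\begin{equation}\label{norms}
\begin{split}
\|u\|_{Q,m}&\eqsim\ell(Q)^{-m}\|u\|_Q+\|\nabla^mu\|_Q\\
&\eqsim\ell(Q)^{-m}\|\omega_Qu\|_2+\|\nabla^m(\omega_Qu)\|_2.
\end{split}
\end{equation}
For the first equivalence, apply \eqref{interp} on Euclidean cubes of side $\ell(Q)$, where $\psi_Q(\cdot,t)$ is comparable to a constant. For the second, use Leibniz' rule, \eqref{slow}, and \eqref{interp} on $\R^n$. We also set
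\[
\tn{u}_Q=\|u\|_{Q,m}+\|\Dt(\omega_Qu)\|_2.
\]

A function $u$ on $O\times\R$ or on $\R^{n+1}$ {\em obeys the boundary conditions} if, for almost every $t$, we have $\chi u(\cdot,t)|_O\in V$ for all $\chi\in C_c^\infty(\R^n)$. By approximation, this property is preserved under multiplication by functions that are $C^m$ in $x$. Let $V(Q)$ consist of the functions $u$ on $O\times\R$ that obey the boundary conditions and satisfy $\|Ju\|_Q<\infty$. By \eqref{local}, \eqref{slow} and a cut-off at infinity,
\[
V(Q)=\omega_Q^{-1}L^2(\R;V).
\]
If $Q\le S$, then $\psi_Q\le\psi_S\le1$, and so $L^2(\R;V)\subset V(S)\subset V(Q)$.

\section{A local \texorpdfstring{$Tb$}{Tb} theorem for averages of finite rank}\label{sec:Tb}

In this section $\T$ is any countable rooted tree of finite height, and $X$ is a Hilbert space. Each $Q\in\T$ has a closed subspace $X_Q\subset X$, with orthogonal projection $1_Q$. The spaces $X_Q$, $Q\in\ch(S)$, are assumed to be pairwise orthogonal subspaces of $X_S$.

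An {\em averaging system of rank $d$} is a family of bounded linear maps $\Lambda_Q:X\to\C^d$ such that $\Lambda_Q=\Lambda_Q1_Q$ and, for $Q\in\ch(S)$,
\begin{equation}\label{averaging}
f\in X_Q,\quad\Lambda_Qf=0\quad\Longrightarrow\quad\Lambda_Sf=0.
\end{equation}
Means over dyadic cubes with respect to an arbitrary measure are an example of rank one.

\begin{thm}\label{Tb}
Let $(\Lambda_Q)$ be an averaging system of rank $d$, and let $T_Q$ be linear maps from $\C^d$ into Hilbert spaces. Suppose that for each $S\in\T$ and $f\in X_S$ there is $b\in X_S$ with
\begin{equation}\label{testing}
\Lambda_Sb=\Lambda_Sf,\qquad\|b\|^2+\sum_{Q\le S}\|T_Q\Lambda_Qb\|^2\le B\|f\|^2.
\end{equation}
Then
\[
\sum_{Q\in\T}\|T_Q\Lambda_Qf\|^2\le C(d,B)\|f\|^2,\qquad f\in X.
\]
\end{thm}

The proof uses two lemmata. Call a family of subspaces $\F_Q\subset X_Q$ {\em coherent} if $\dim\F_Q\le d$ and $1_Q\F_S\subset\F_Q$ for $Q\in\ch(S)$. The inclusion then holds for all $Q\le S$.

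\subsection*{A Carleson embedding}
The first lemma is the embedding theorem of Culiuc and Treil \cite{CT}. We include their argument, adapted to our notation and without attention to the constant.

\begin{lem}\label{carleson}
Let $(\F_Q)$ be coherent, with orthogonal projections $E_Q$. Let $U_Q$ be linear maps from $\F_Q$ into Hilbert spaces such that
\[
\sum_{Q\le S}\|U_Q1_Qh\|^2\le a\|h\|^2,\qquad S\in\T,\quad h\in\F_S.
\]
Then $\sum_Q\|U_QE_Qf\|^2\le C_da\|f\|^2$ for all $f\in X$, where $C_d=(2d+2)^{2d}$.
\end{lem}

\begin{proof}
We may take $a=1$. Define the operator $Y_S$ on $\F_S$ by $\langle Y_Sh,h\rangle=\sum_{Q\le S}\|U_Q1_Qh\|^2$. Then $0\le Y_S\le1$. For $s>0$ put
\[
\Phi_S=\min_{h\in\F_S}\big(\|1_Sf-h\|^2+s\langle Y_Sh,h\rangle\big).
\]
The minimum is attained at $h_S(s)=(1+sY_S)^{-1}E_Sf$. For each child $Q$ of $S$, the vector $1_Qh_S(s)$ competes in the definition of $\Phi_Q$. By the orthogonality of the spaces $X_Q$,
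\[
\Phi_S\ge s\|U_Sh_S(s)\|^2+\sum_{Q\in\ch(S)}\Phi_Q.
\]
At the root, $h=0$ gives $\Phi\le\|f\|^2$. Iteration yields
\begin{equation}\label{bellman}
s\sum_Q\|U_Qh_Q(s)\|^2\le\|f\|^2.
\end{equation}
By Cramer's rule, $\det(1+sY_Q)U_Qh_Q(s)$ is a polynomial in $s$ of degree less than $d$. Its $d$-th finite difference vanishes, and its value at $s=0$ is $U_QE_Qf$. Hence
\[
\|U_QE_Qf\|\le(1+d)^d\sum_{j=1}^d\binom dj\|U_Qh_Q(j)\|.
\]
Minkowski's inequality and \eqref{bellman} complete the proof.
\end{proof}

\subsection*{Adapted averages}
Assume the hypotheses of Theorem \ref{Tb}. Let $\F_Q=(\ker\Lambda_Q)^\perp\subset X_Q$, with orthogonal projection $E_Q$. Then $\Lambda_Q=\Lambda_QE_Q$, and the two maps $\Lambda_Q$ and $E_Q$ have the same kernel. The family $(\F_Q)$ is coherent. Indeed, if $h\in\F_S$, $Q\in\ch(S)$ and $\Lambda_Qf=0$, then \eqref{averaging} gives $\langle1_Qh,f\rangle=\langle h,1_Qf\rangle=0$.

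The second lemma turns the testing functions into another coherent family, whose angle to the first is controlled.

\begin{lem}\label{adapted}
There is a coherent family $(\G_Q)$, with orthogonal projections $E_Q'$, such that for all $S\in\T$:
\begin{itemize}
\item[{\em a)}] $\sum_{Q\le S}\|T_Q\Lambda_Qb\|^2\le B\|b\|^2$ for $b\in\G_S$;
\item[{\em b)}] $\|E_S'h\|^2\ge B^{-1}\|h\|^2$ for $h\in\F_S$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\mathcal N_S(b)=\|b\|^2+\sum_{Q\le S}\|T_Q\Lambda_Qb\|^2$. By Fatou's lemma, the vectors $b\in X_S$ with $\mathcal N_S(b)<\infty$ form a Hilbert space under $\mathcal N_S^{1/2}$. For $h\in\F_S$, the condition $E_Sb=h$ defines a closed affine subspace, which is non-empty by \eqref{testing}. Let $b_Sh$ be its unique element of least norm. Then $b_S$ is linear and
\[
\|h\|^2\le\|b_Sh\|^2\le\mathcal N_S(b_Sh)\le B\|h\|^2.
\]
Set $\G_S=b_S\F_S$. This gives a). For $h\neq0$ we have
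\[
\|E_S'h\|\ge\frac{|\langle h,b_Sh\rangle|}{\|b_Sh\|}=\frac{\|h\|^2}{\|b_Sh\|},
\]
which gives b).

To prove coherence, let $b=b_Sh$ and $Q\in\ch(S)$. Put $e=b_QE_Qb-1_Qb$. Then $e\in X_Q$ and $\Lambda_Qe=0$, so $\Lambda_Se=0$ by \eqref{averaging}. Also $\Lambda_Re=0$ whenever $R\le Q'$ for another child $Q'$ of $S$. Thus $E_S(b+e)=h$ and
\[
\mathcal N_S(b+e)-\mathcal N_S(b)=\mathcal N_Q(b_QE_Qb)-\mathcal N_Q(1_Qb)\le0.
\]
Uniqueness of the minimizer forces $e=0$, that is, $1_Qb\in\G_Q$.
\end{proof}

The operators $b_QE_Q$ correspond to the adapted conditional expectations of \cite[Section 3]{HV}.

\begin{proof}[Proof of Theorem \ref{Tb}]
Let $M_Q$ be the restriction of $E_QE_Q'$ to $\F_Q$. It is self-adjoint, and its spectrum lies in $[B^{-1},1]$ by Lemma \ref{adapted}. Put $U_Q^k=T_Q\Lambda_QM_Q^kE_Q$. Suppose that, for some $k\ge0$,
\begin{equation}\label{step}
\sum_{Q\le S}\|U_Q^kb\|^2\le a_k\|b\|^2,\qquad S\in\T,\quad b\in\G_S.
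\end{equation}
For $k=0$ this holds with $a_0=B$. Lemma \ref{carleson} for the family $(\G_Q)$ gives
\[
\sum_Q\|U_Q^kE_Q'f\|^2\le C_da_k\|f\|^2,\qquad f\in X.
\]
If $f=h\in\F_S$ and $Q\le S$, then $1_Qh\in\F_Q$, and so $U_Q^kE_Q'h=U_Q^{k+1}1_Qh$. We may therefore apply Lemma \ref{carleson} again, now for the family $(\F_Q)$:
\begin{equation}\label{powers}
\sum_Q\|U_Q^{k+1}f\|^2\le C_d^2a_k\|f\|^2,\qquad f\in X.
\end{equation}
This contains \eqref{step} for $k+1$. By induction, \eqref{powers} holds for all $k\ge0$, with $a_k=C_d^{2k}B$.

Let $\mu_i$ be the eigenvalues of $M_Q$. Expanding the Cayley--Hamilton identity $\prod_i(1-M_Q/\mu_i)=0$, we get
\[
1=\sum_{k=1}^d\alpha_{Q,k}M_Q^k\quad\text{on }\F_Q,\qquad|\alpha_{Q,k}|\le(1+B)^d.
\]
Hence $T_Q\Lambda_Q=\sum_{k=1}^d\alpha_{Q,k}U_Q^k$, and \eqref{powers} proves the theorem.
\end{proof}

\section{Norm estimates for polynomial approximation}\label{sec:norm}

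We return to the cubes of Section \ref{prep}. Let $\Pi_Q$ be the orthogonal projection of $L^2(\R^{n+1},\psi_Q)$ onto $\Pol$, and put
\[
\beta_Q(u)=\ell(Q)^{-m}\|u-\Pi_Qu\|_Q.
\]

\begin{prop}\label{dorronsoro}
For every cube $S$ and $u\in W(S)$,
\[
\sum_{Q\le S}\beta_Q(u)^2\lesssim\tn{u}_S^2.
\]
\end{prop}

The estimates on a single cube come first.

\begin{lem}\label{single}
Let $r=\ell(Q)$, $P\in\Pol$ and $u\in W(Q)$. Then
\begin{itemize}
\item[{\em a)}] $\|P\|_{Q,m}\lesssim r^{-m}\|P\|_Q$;
\item[{\em b)}] $\|\langle Ju\rangle_Q\|_Q\lesssim r^{-m}\|u\|_Q$;
\item[{\em c)}] $\beta_Q(u)\lesssim r\|\nabla^{m+1}u\|_Q+r^m\|\partial_tu\|_Q$ if $u\in C^{m+1}$;
\item[{\em d)}] $\|u-\Pi_Qu\|_{Q,m}\lesssim\beta_Q(u)+\|Ju\|_Q$;
\item[{\em e)}] $\|J\Pi_Qu-\langle Ju\rangle_Q\|_Q\lesssim\beta_Q(u)+r\|Ju\|_Q$.
\end{itemize}
\end{lem}

\begin{proof}
Part a) follows by scaling, as $\Pol$ is finite-dimensional. Part b) follows from integration by parts, \eqref{slow} and $r\le1$.

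Young's convolution inequality on each half-line gives
\[
\int_\R|f(x)-f(0)|^2e^{-2|x|}\,dx\le\int_\R|f'(x)|^2e^{-2|x|}\,dx.
\]
So the measure $\varphi\,dx$ satisfies a Poincar\'e inequality, and so do its products. In particular, for $f$ independent of $t$,
\begin{equation}\label{poincare}
\|f-\langle f\rangle_Q\|_Q\lesssim r\|\nabla f\|_Q.
\end{equation}
Let $\bar u(x)$ be the average of $u(x,\cdot)$ with respect to the time factor of $\psi_Q$. The inequality in the time variable gives $\|u-\bar u\|_Q\lesssim r^{2m}\|\partial_tu\|_Q$. Choose $P\in\Pol$ with $\langle J(\bar u-P)\rangle_Q=0$; this is a triangular system for its coefficients. Then $m+1$ applications of \eqref{poincare} and Jensen's inequality give $\|\bar u-P\|_Q\lesssim r^{m+1}\|\nabla^{m+1}u\|_Q$. This proves c).

Now let $P=\Pi_Qu$. The constant $\nabla^mP$ equals $\langle\nabla^mu\rangle_Q+\langle\nabla^m(P-u)\rangle_Q$. By b), its norm is $\lesssim\|Ju\|_Q+\beta_Q(u)$, and d) follows from \eqref{norms}. For e), write
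\[
JP-\langle Ju\rangle_Q=\big(JP-\langle JP\rangle_Q\big)+\langle J(P-u)\rangle_Q.
\]
The last term is controlled by b). By \eqref{poincare} and $\nabla^{m+1}P=0$, the first term has norm $\lesssim r\|JP\|_Q$, which is controlled by d).
\end{proof}

\begin{proof}[Proof of Proposition \ref{dorronsoro}]
Put $v=\omega_Su$ and $\rho(\xi,\sigma)=\ell(S)^{-1}+|\xi|+|\sigma|^{1/(2m)}$. By \eqref{norms}, $\|\rho^m\hat v\|_2\eqsim\tn{u}_S$. For $r=2^{-k}\le\ell(S)$, define $v_r$ by $\hat v_r=1_{\{r\rho\le1\}}\hat v$, and let $u_r=\omega_S^{-1}v_r$. Then
\[
\beta_Q(u)\le r^{-m}\|u-u_r\|_Q+\beta_Q(u_r)\qquad\text{if }\ell(Q)=r.
\]
Lemma \ref{single} c), Leibniz' rule and \eqref{slow} give
\begin{align*}
\sum_{Q\le S,\ \ell(Q)=r}\beta_Q(u)^2
&\lesssim r^{-2m}\|u-u_r\|_S^2+r^2\|\nabla^{m+1}u_r\|_S^2+r^{2m}\|\partial_tu_r\|_S^2\\
&\lesssim\int_{r\rho>1}r^{-2m}|\hat v|^2+\int_{r\rho\le1}\big(r^2\rho^{2m+2}+r^{2m}\rho^{4m}\big)|\hat v|^2\\
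&\lesssim\int\min\{r\rho,(r\rho)^{-1}\}^2\rho^{2m}|\hat v|^2.
\end{align*}
The minimum has a uniformly bounded sum over dyadic $r$.
\end{proof}

\section{Decomposition of a parabolic operator}\label{sec:dec}

We show that, up to a square-summable error, the resolvent on a cube depends only on the pair $(\Pi_Qu,\langle Ju\rangle_Q)$. To do so we must let the resolvent act on polynomials.

\subsection*{Weighted resolvents}

\begin{lem}\label{resolvent}
There is $\varepsilon_0\in(0,1)$ with the following property. Let $0<s\le\varepsilon_0\ell(Q)$, and let $f$ and $F$ be functions on $O\times\R$ with $\|f\|_Q+\|F\|_Q<\infty$. Then the equation
\[
s^{-2m}u+Hu=f+J^*F
\]
has exactly one solution $u\in V(Q)$. Its extension $\tilde u=\omega_Q^{-1}\Ext(\omega_Qu)$ to $\R^{n+1}$ satisfies
\[
s^{-m}\|\tilde u\|_Q+\tn{\tilde u}_Q\lesssim s^m\|f\|_Q+\|F\|_Q,
\]
uniformly in $s$.
\end{lem}

\begin{proof}
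Write $\omega=\omega_Q$, $r=\ell(Q)$ and $J_\pm v=\omega^{\pm1}J(\omega^{\mp1}v)$. For $v\in V$ and each $t$, Leibniz' rule, \eqref{slow} and \eqref{interpV} give
\[
\|J_\pm v-Jv\|_2\lesssim\sum_{j<m}r^{j-m}\|\nabla^jv\|_2\lesssim\frac sr\|v\|_{V_s}.
\]
Multiplication by $\omega^{\pm1}$ preserves our class of test functions. Hence $u\in V(Q)$ is a solution if and only if $v=\omega u\in L^2(\R;V)$ solves $\partial_tv+\mathfrak b_t(v,\cdot)=\Phi$, where
\begin{align*}
\mathfrak b_t(v,w)&=s^{-2m}\langle v,w\rangle+\langle AJ_+v,J_-w\rangle-\langle\omega^{-1}(\partial_t\omega)v,w\rangle,\\
\Phi(w)&=\langle\omega f,w\rangle+\langle\omega F,J_-w\rangle.
\end{align*}
The form $\mathfrak b_t$ differs from $s^{-2m}\langle v,w\rangle+\langle AJv,Jw\rangle$ by at most $C(s/r)\|v\|_{V_s}\|w\|_{V_s}$. For small $\varepsilon_0$ it is therefore uniformly bounded and coercive in the norm of $V_s$. Theorem \ref{lions} gives existence, uniqueness, and the bound
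\[
s^{-m}\|v\|_2+\|Jv\|_2+\|\Dt v\|_2\lesssim s^m\|f\|_Q+\|F\|_Q.
\]
The operator $\Ext$ acts in $x$ alone, so by \eqref{ext} the same bound holds for $\Ext v$. Now use \eqref{norms}.
\end{proof}

Take $f=0$ and $F=Ag$ with a constant $g\in\J$. Lemma \ref{single} b) then gives $|\langle J\tilde u\rangle_Q|\lesssim(s/\ell(Q))^m|g|$. We fix $\varepsilon\in(0,\varepsilon_0]$ so small that the left hand side is at most $|g|/2$ when $s$ equals
\[
s_Q=\varepsilon\ell(Q).
\]
Denote the solution for $s=s_Q$ by $G_Q(f+J^*F)$, and its extension by $\tilde G_Q(f+J^*F)$. Thus
\begin{equation}\label{half}
|\langle J\tilde G_QJ^*Ag\rangle_Q|\le\tfrac12|g|,\qquad g\in\J,
\end{equation}
and
\begin{equation}\label{Gbound}
\ell(Q)^{-m}\|G_Q(f+J^*F)\|_Q\lesssim\ell(Q)^m\|f\|_Q+\|F\|_Q.
\end{equation}

\subsection*{The principal part}
Functions on $\R^{n+1}$ are restricted to $O\times\R$ whenever they enter an equation. For $u$ with $\|u\|_Q<\infty$, and for $(P,g)\in\Pol\times\J$, define two functions on $O\times\R$:
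\begin{align*}
\Theta_Qu&=\ell(Q)^{-m}\big(u-s_Q^{-2m}G_Qu\big),\\
T_Q(P,g)&=\Theta_QP+\ell(Q)^{-m}G_QJ^*A(g-JP).
\end{align*}
Since $HP=J^*AJP$, the function $w=\ell(Q)^mT_Q(P,g)$ satisfies
\begin{equation}\label{wproblem}
s_Q^{-2m}w+Hw=J^*Ag,\qquad P-w\in V(Q).
\end{equation}
So $P$ prescribes the boundary values of $w$, and $g$ prescribes the source. It is important that they are independent variables.

\begin{prop}\label{principal}
For every cube $S$ and $u\in W(S)$,
\[
\sum_{Q\le S}\big\|\Theta_Qu-T_Q(\Pi_Qu,\langle Ju\rangle_Q)\big\|_Q^2\lesssim\tn{u}_S^2.
\]
\end{prop}

\begin{proof}
The function inside the norm is
\[
\Theta_Q(u-\Pi_Qu)+\ell(Q)^{-m}G_QJ^*A\big(J\Pi_Qu-\langle Ju\rangle_Q\big).
\]
By \eqref{Gbound} and Lemma \ref{single} e), its norm is $\lesssim\beta_Q(u)+\ell(Q)\|Ju\|_Q$. The first term is summed by Proposition \ref{dorronsoro}. Summing the square of the second over each generation leaves a geometric series.
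\end{proof}

\section{Capacities on a tree}\label{sec:cap}

Here we realize the pairs $(\Pi_Qu,\langle Ju\rangle_Q)$ as the values of an averaging system. Fix $Q_0\in\D_0$ and $K\ge1$, and let
\[
\T=\{Q\le Q_0:\ell(Q)\ge2^{-K}\}.
\]
In this section and the next, all cubes belong to $\T$, and no constant depends on $Q_0$ or $K$. The cubes of side $2^{-K}$ are the {\em leaves}, and $\Lf(S)$ is the set of leaves $Q\le S$.

\subsection*{Configurations}
For a leaf $Q$ and $P\in\Pol$, define
\begin{equation}\label{capdef}
\capa_Q(P)=\|P\|_Q^2+\min_y\|y\|_{Q,m}^2,
\end{equation}
where $y$ ranges over the functions in $W(Q)$ for which $P-y$ obeys the boundary conditions. The minimum is the squared distance from $P$ to a closed subspace of $W(Q)$. Hence $\capa_Q$ is a positive definite quadratic form on $\Pol$.

A {\em configuration} below $S$ consists of polynomials $v_Q\in\Pol$ for $Q\le S$, and vectors $g_Q\in\J$ for $Q\in\Lf(S)$, with finite energy
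\begin{equation}\label{energy}
\begin{split}
e_S(v,g)={}&\sum_{Q<S}\ell(Q)^{-2m}\|v_Q-v_{Q^{(1)}}\|_Q^2\\
&+\sum_{Q\in\Lf(S)}\big(\capa_Q(v_Q)+\|g_Q\|_Q^2\big).
\end{split}
\end{equation}
For the other cubes $Q\le S$ we put $g_Q=\mu(Q)^{-1}\sum_{R\in\Lf(Q)}\mu(R)g_R$. By Jensen's inequality,
\begin{equation}\label{jensen}
\|g_S\|_S^2\le e_S(v,g).
\end{equation}

Each term of \eqref{energy} is the square of a Hilbert norm on $\Pol$ or on $\J$. Let $X$ be the orthogonal sum of these spaces, one for each term of $e_{Q_0}$. Let $X_S$ be the sum of those that occur in $e_S$. These subspaces are as required in Section \ref{sec:Tb}. Listing the differences $v_Q-v_{Q^{(1)}}$ and the values at the leaves gives an element $I_S(v,g)\in X_S$ with $\|I_S(v,g)\|^2=e_S(v,g)$.

Each $v_Q$ is recovered from finitely many of these coordinates by following a path to a leaf. Thus $v_Q$ and $g_Q$ depend continuously on $I_S(v,g)$, and $I_S$ is injective with closed range. For $f\in X$, let $I_S(v,g)$ be the orthogonal projection of $f$ onto this range, and define
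\[
\Lambda_Sf=(v_S,g_S)\in\Pol\times\J.
\]
For $Q\le S$, the vector $1_QI_S(v,g)$ is the image under $I_Q$ of the restricted configuration. Consequently,
\begin{equation}\label{readoff}
\Lambda_QI_S(v,g)=(v_Q,g_Q),\qquad Q\le S.
\end{equation}

\begin{lem}\label{isaveraging}
The maps $\Lambda_Q$ form an averaging system of rank $\dim(\Pol\times\J)$.
\end{lem}

\begin{proof}
Only \eqref{averaging} needs proof. Let $Q\in\ch(S)$, $f\in X_Q$ and $\Lambda_Qf=0$. Then $f=f'+I_Q(v,g)$, where $f'\in X_Q$ is orthogonal to the range of $I_Q$, and $v_Q=0$, $g_Q=0$. Since $1_Q$ maps the range of $I_S$ into that of $I_Q$, the vector $f'$ is orthogonal to the range of $I_S$. So $\Lambda_Sf'=0$. Extend $(v,g)$ by zero to a configuration below $S$. All the new coordinates vanish, so $I_Q(v,g)=I_S(v,g)$. Moreover $v_S=0$ and $g_S=0$. Hence $\Lambda_Sf=0$.
\end{proof}

\subsection*{From functions to configurations}

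\begin{lem}\label{analysis}
Let $P\in\Pol$, $\gamma\in\J$ and $q\in W(S)$ with $\tn{q}_S<\infty$. Suppose that $P-q$ obeys the boundary conditions. Then
\[
v_Q=P-\Pi_Qq,\qquad g_Q=\gamma-\langle Jq\rangle_Q\qquad(Q\le S)
\]
defines a configuration, and $e_S(v,g)\lesssim\tn{q}_S^2+\|P\|_S^2+\|\gamma\|_S^2$.
\end{lem}

\begin{proof}
By \eqref{split}, the formula for $g_Q$ agrees with averaging over the leaves. If $Q\in\ch(R)$, then $v_R-v_Q=\Pi_Q(q-\Pi_Rq)$. Therefore
\[
\sum_{Q\in\ch(R)}\ell(Q)^{-2m}\|v_Q-v_R\|_Q^2\le4^m\beta_R(q)^2.
\]
At a leaf, we may take $y=q-\Pi_Qq$ in \eqref{capdef}, since $v_Q-y=P-q$. As $v_Q=\Pi_Q(P-q)$, Lemma \ref{single} d) gives
\[
\capa_Q(v_Q)+\|g_Q\|_Q^2\lesssim\|P\|_Q^2+\|\gamma\|_Q^2+\|Jq\|_Q^2+\beta_Q(q)^2.
\]
The leaves form a single generation. Summing and using Proposition \ref{dorronsoro} proves the claim.
\end{proof}

\subsection*{From configurations to functions}
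The converse step glues the data at the leaves into one function. It is the reason for using smooth cubes.

\begin{lem}\label{gluing}
Let $(v,g)$ be a configuration below $S$, and let $P=v_S$. There is $y\in W(S)$, independent of $t$, such that $P-y$ obeys the boundary conditions and
\[
\tn{y}_S^2+\|P\|_S^2\lesssim e_S(v,g).
\]
\end{lem}

\begin{proof}
Write $e=e_S(v,g)$. Consider first functions $f_Q$ indexed by the cubes $Q\le S$ of one side length $r$. By \eqref{split} and the Cauchy--Schwarz inequality, $|\sum_Q\psi_Qa_Q|^2\le\psi_S\sum_Q\psi_Q|a_Q|^2$ for any $a_Q$. Together with Leibniz' rule and \eqref{slow}, this gives
\begin{equation}\label{onescale}
\Big\|\nabla^j\Big(\omega_S^{-1}\sum_Q\psi_Qf_Q\Big)\Big\|_2^2\lesssim\sum_Q\sum_{i\le j}r^{2(i-j)}\|\nabla^if_Q\|_Q^2,\qquad j\le m+1.
\end{equation}
Applied to tails, this estimate also justifies the convergence of the series below.

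For each leaf $Q$, let $y_Q$ attain the minimum in the definition of $\capa_Q(v_Q)$. Define $z$ by
\[
\psi_S(P-z)=\sum_{Q\in\Lf(S)}\psi_Q(v_Q-y_Q).
\]
The leaves have a fixed size, so $\sum_Q\|v_Q-y_Q\|_{Q,m}^2<\infty$ by Lemma \ref{single} a). After division by $\psi_S$, the series thus converges in $W(S)$. Each term obeys the boundary conditions, and hence so does $P-z$. The case $j=0$ of \eqref{onescale} gives $\|P-z\|_S^2\lesssim e$.

Writing each $v_Q$ as $P$ plus a sum of differences and using \eqref{split}, we obtain $\omega_Sz=F_*-\sum_rF_r$. Here $r$ runs over the dyadic numbers in $[2^{-K},\ell(S))$, and
\[
F_*=\omega_S^{-1}\sum_{Q\in\Lf(S)}\psi_Qy_Q,\qquad
F_r=\omega_S^{-1}\sum_{Q<S,\ \ell(Q)=r}\psi_Q(v_Q-v_{Q^{(1)}}).
\]
By \eqref{onescale}, $\ell(S)^{-m}\|F_*\|_2+\|\nabla^mF_*\|_2\lesssim e^{1/2}$. Let $a_r^2$ be the part of the first sum in \eqref{energy} with $\ell(Q)=r$, so that $\sum_ra_r^2\le e$. By \eqref{onescale} and Lemma \ref{single} a),
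\[
\|\nabla^jF_r\|_2\lesssim r^{m-j}a_r,\qquad j\le m+1.
\]
For $j=0$ this yields $\ell(S)^{-m}\sum_r\|F_r\|_2\lesssim e^{1/2}$. For $r\le r'$, Plancherel's theorem gives
\[
|\langle\nabla^mF_r,\nabla^mF_{r'}\rangle|\le\|\nabla^{m-1}F_r\|_2\|\nabla^{m+1}F_{r'}\|_2\lesssim\frac r{r'}\,a_ra_{r'}.
\]
Schur's test now shows that $\|\nabla^m\sum_rF_r\|_2^2\lesssim e$. By \eqref{norms}, $\|z\|_{S,m}^2\lesssim e$. It follows that $\|P\|_S^2\lesssim e$ as well.

Finally, let $y(x)$ be the average of $z(x,\cdot)$ with respect to the time factor of $\psi_S$. Since $V$ is closed and $P$ is independent of $t$, the function $P-y$ obeys the boundary conditions. Jensen's inequality gives $\|y\|_{S,m}\le\|z\|_{S,m}$. Moreover,
\[
\|\Dt(\omega_Sy)\|_2^2\le\|\omega_Sy\|_2\|(\partial_t\omega_S)y\|_2\lesssim\ell(S)^{-2m}\|y\|_S^2.
\]
Thus $\tn{y}_S^2\lesssim e$.
\end{proof}

\section{Testing functions}\label{sec:test}

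We now verify the remaining hypothesis of Theorem \ref{Tb}. The maps $T_Q$ of Section \ref{sec:dec} are regarded as taking values in $L^2(O\times\R,\psi_Q)$.

\begin{prop}\label{testfun}
For each $S\in\T$ and $f\in X_S$, there is $b\in X_S$ such that
\[
\Lambda_Sb=\Lambda_Sf,\qquad\|b\|^2+\sum_{Q\le S}\|T_Q\Lambda_Qb\|_Q^2\lesssim\|f\|^2.
\]
\end{prop}

The vector $b$ comes from a solution of \eqref{wproblem} on the cube $S$, with a suitably adjusted source.

\begin{lem}\label{solution}
Let $\Lambda_Sf=(P,\gamma_0)$. There are $\gamma\in\J$ and $q\in W(S)$ such that
\begin{itemize}
\item[{\em a)}] $s_S^{-2m}q+Hq=J^*A\gamma$, and $P-q$ obeys the boundary conditions;
\item[{\em b)}] $\gamma-\langle Jq\rangle_S=\gamma_0$;
\item[{\em c)}] $\tn{q}_S+\|P\|_S+\|\gamma\|_S\lesssim\|f\|$.
\end{itemize}
\end{lem}

\begin{proof}
By the definition of $\Lambda_S$, there is a configuration with $(v_S,g_S)=(P,\gamma_0)$ and energy at most $\|f\|^2$. Let $y$ be given by Lemma \ref{gluing}. That lemma and \eqref{jensen} show that
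\[
\tn{y}_S+\|P\|_S+\|\gamma_0\|_S\lesssim\|f\|.
\]
Put
\[
q_0=y-\tilde G_S\big(s_S^{-2m}y+J^*AJy\big).
\]
Since $y$ is independent of $t$, we have $s_S^{-2m}q_0+Hq_0=0$. The function $P-q_0$ obeys the boundary conditions, and $\tn{q_0}_S\lesssim\|f\|$ by Lemma \ref{resolvent}.

For any $\gamma\in\J$, the function $q=q_0+\tilde G_SJ^*A\gamma$ satisfies a). Condition b) is the linear equation
\[
\gamma-\langle J\tilde G_SJ^*A\gamma\rangle_S=\gamma_0+\langle Jq_0\rangle_S.
\]
By \eqref{half} it has a solution, and $\|\gamma\|_S\le2\|\gamma_0\|_S+2\|Jq_0\|_S\lesssim\|f\|$. Another application of Lemma \ref{resolvent} gives c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{testfun}]
Take $P$, $\gamma$ and $q$ from Lemma \ref{solution}. Lemma \ref{analysis} and \eqref{readoff} provide $b'\in X_S$ with $\|b'\|\lesssim\|f\|$ and
\[
\Lambda_Qb'=(P,\gamma)-(\Pi_Qq,\langle Jq\rangle_Q),\qquad Q\le S.
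\]
Fix $Q\le S$, and let $w=\ell(Q)^mT_Q(P,\gamma)$. Subtracting \eqref{wproblem} from the equation for $q$, we find that $q-w\in V(Q)$ and
\[
s_Q^{-2m}(q-w)+H(q-w)=\big(s_Q^{-2m}-s_S^{-2m}\big)q.
\]
By the uniqueness in Lemma \ref{resolvent}, $q-w=(s_Q^{-2m}-s_S^{-2m})G_Qq$. Hence
\[
T_Q\Lambda_Qb'=\big[\Theta_Qq-T_Q(\Pi_Qq,\langle Jq\rangle_Q)\big]+\ell(Q)^{-m}s_S^{-2m}G_Qq.
\]
Proposition \ref{principal} and \eqref{Gbound} now give
\begin{align*}
\sum_{Q\le S}\|T_Q\Lambda_Qb'\|_Q^2
&\lesssim\tn{q}_S^2+\ell(S)^{-4m}\sum_{Q\le S}\ell(Q)^{2m}\|q\|_Q^2\\
&\lesssim\tn{q}_S^2+\ell(S)^{-2m}\|q\|_S^2\lesssim\|f\|^2.
\end{align*}

It remains to correct the value $\Lambda_Sb'=(P-P',\gamma_0)$, where $P'=\Pi_Sq$. Note that $\ell(S)^{-m}\|P'\|_S\lesssim\|f\|$. Let $b''$ be the image under $I_S$ of the configuration with $v_S=P'$ and all other entries zero. If $S$ is not a leaf, its energy is $4^m\ell(S)^{-2m}\|P'\|_S^2$. If $S$ is a leaf, take $y=P'$ in \eqref{capdef} and use Lemma \ref{single} a). In both cases $\|b''\|\lesssim\|f\|$. Furthermore, $\Lambda_Qb''=0$ for $Q<S$, while
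\[
\|T_S\Lambda_Sb''\|_S=\|T_S(P',0)\|_S\lesssim\|P'\|_{S,m}\lesssim\|f\|
\]
by \eqref{Gbound} and Lemma \ref{single} a). Thus $b=b'+b''$ has the required properties.
\end{proof}

\section{Synthesis}\label{sec:synth}

We combine the preceding sections into a quadratic estimate for $H$, and deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in\En$ and $\tilde u=\Ext u$. We first note that
\begin{equation}\label{roots}
\sum_{Q_0\in\D_0}\tn{\tilde u}_{Q_0}^2\lesssim\|J\tilde u\|_2^2+\|\Dt\tilde u\|_2^2\lesssim\|u\|_\En^2.
\end{equation}
For the spatial derivatives, this follows from \eqref{split} and \eqref{ext}. For the time derivative, consider the map $h\mapsto(\omega_{Q_0}h)_{Q_0}$ from $W^{\vartheta,2}(\R;L^2(\R^n))$ to the $\ell^2$-sum of copies of this space. It is bounded for $\vartheta=0$ and $\vartheta=1$ by \eqref{split} and \eqref{slow}, hence for $\vartheta=1/2$ by interpolation.

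Fix $Q_0$ and $K$. Apply Lemma \ref{analysis} with $S=Q_0$, $P=0$, $\gamma=0$ and $q=-\tilde u$. It gives $f\in X$ with $\|f\|\lesssim\tn{\tilde u}_{Q_0}$ and $\Lambda_Qf=(\Pi_Q\tilde u,\langle J\tilde u\rangle_Q)$ for all $Q\in\T$. By Lemma \ref{isaveraging} and Proposition \ref{testfun}, Theorem \ref{Tb} applies. Combining it with Proposition \ref{principal}, we obtain
\[
\sum_{Q\in\T}\|\Theta_Qu\|_Q^2\lesssim\tn{\tilde u}_{Q_0}^2+\sum_{Q\in\T}\|T_Q\Lambda_Qf\|_Q^2\lesssim\tn{\tilde u}_{Q_0}^2.
\]
Put $\tau_k=(\varepsilon2^{-k})^{2m}$. For $Q\in\D_k$, the uniqueness in Lemma \ref{resolvent} shows that $s_Q^{-2m}G_Qu=(1+\tau_kH)^{-1}u$. Let $K\to\infty$ and sum over $Q_0$. By \eqref{split} and \eqref{roots},
\begin{equation}\label{quadratic}
\sum_{k\ge0}\tau_k^{-1}\|u-(1+\tau_kH)^{-1}u\|_2^2\lesssim\|u\|_\En^2.
\end{equation}
Lemma \ref{discrete} now gives $\En\subset\dom\sqrt H$ and $\|\sqrt Hu\|_2\lesssim\|u\|_\En$. After reversing time, the same holds for $H^*$.

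For the converse we use the device of Kaplan \cite{Kaplan}, as in \cite{AEN}. Let $u\in\dom H\subset\En$, and let $\delta=\lambda/(2\|A\|_\infty)$. Define $v\in\En$ through its Fourier transform in time by $\hat v(\sigma)=(1+i\delta\operatorname{sgn}\sigma)\hat u(\sigma)$. Then $\|v\|_\En\lesssim\|u\|_\En$, and \eqref{garding} gives
\[
\re\langle Hu,v\rangle\ge\delta\|\Dt u\|_2^2+\big(\lambda-\delta\|A\|_\infty\big)\|Ju\|_2^2\gtrsim\|u\|_\En^2.
\]
On the other hand,
\[
|\langle Hu,v\rangle|=|\langle\sqrt Hu,\sqrt{H^*}v\rangle|\lesssim\|\sqrt Hu\|_2\|u\|_\En.
\]
So $\|u\|_\En\lesssim\|\sqrt Hu\|_2$ on $\dom H$. Since $\dom H$ is a core for $\sqrt H$ and $\En$ is complete, we conclude that $\dom\sqrt H\subset\En$, with the same inequality.
\end{proof}

\section{Elliptic operators and homogeneous estimates}\label{sec:ell}

The two remaining results follow by passing to limits.

\begin{proof}[Proof of Theorem \ref{elliptic}]
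Let $v\in V$ and $0<h\le1$. Apply \eqref{quadratic} to $u(x,t)=\eta(t)v(x)$, where $\hat\eta=(2h)^{-1/2}1_{[-h,h]}$. Since $A$ does not depend on $t$, the Fourier transform in time turns $H$ into $i\sigma+L$. Therefore
\[
\sum_{k\ge0}\frac{1}{2h\tau_k}\int_{-h}^h\big\|v-(1+\tau_k(i\sigma+L))^{-1}v\big\|_2^2\,d\sigma\lesssim\|Jv\|_2^2.
\]
Let $h\to0$. By the continuity of the resolvent and Fatou's lemma, the same bound holds for $\sum_k\tau_k^{-1}\|v-(1+\tau_kL)^{-1}v\|_2^2$. Lemma \ref{discrete} gives $V\subset\dom\sqrt L$ and $\|\sqrt Lv\|_2\lesssim\|Jv\|_2$, and likewise for $L^*$. For $v\in\dom L$ it follows that
\[
\lambda\|Jv\|_2^2\le|\langle\sqrt Lv,\sqrt{L^*}v\rangle|\lesssim\|\sqrt Lv\|_2\|Jv\|_2.
\]
As $\dom L$ is a core for $\sqrt L$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homog}]
By \eqref{interp}, the operator $H+1$ satisfies the hypotheses of Theorem \ref{main}, with $\kappa=1$. The assumptions of the corollary are invariant under the dilations $(x,t)\mapsto(rx,r^{2m}t)$. Applying the theorem on the dilated sets, we obtain $\dom\sqrt{H+\nu}=\En$ and
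\[
\|\sqrt{H+\nu}\,u\|_2\eqsim\|\nabla^mu\|_2+\|\Dt u\|_2+\nu^{1/2}\|u\|_2,
\]
uniformly in $\nu>0$ and in $O$. For a maximal accretive operator, $\dom\sqrt{H+\nu}=\dom\sqrt H$, and $\sqrt{H+\nu}\,u\to\sqrt Hu$ on this domain as $\nu\to0$; see \cite[Section 3.1]{Haase}. This proves the first assertion. The second follows from Theorem \ref{elliptic} in the same way.
\end{proof}

\end{document}
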